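\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\LL{{\mathbb L}}
\def\A{{\mathfrak A}}
\def\cov{{\rm cov}}
\def\Tr{{\rm Tr}}
\def\ep{\varepsilon}
\def\be{\begin{equation}}
\def\en{\end{equation}}

\begin{document}

\title{Gaussian domination for indefinite nearest neighbour interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gaussian domination and the infrared bound are proved for all finite spin systems
on even tori whose nearest neighbour weights form invertible symmetric matrices
with positive entries, and for the hard-core gas. The eigenvalues of the weights
may have any signs, so that antiferromagnetic Potts models are included.
The bounds hold for every local observable, at every positive temperature,
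and in every periodic Gibbs state. They are applied to the concentration of
block sums and to the decay of correlations in pure phases.
\end{abstract}

\maketitle

\section{{\bf Introduction}}

\noindent
Let $S$ be a finite set, and let $\T = (\Z/N\Z)^d$ be the discrete torus of
dimension $d \geq 2$ and of even side $N \geq 4$. Given a function $m>0$ on $S$
and symmetric matrices $w_1,\dots,w_d$ with non-negative entries, consider the
probability measure
\be
\P_N(\sigma) = \frac{1}{Z}\,\prod_{x \in \T} \Big[\, m(\sigma_x)
\prod_{j=1}^d w_j(\sigma_x,\sigma_{x+e_j})\Big], \quad \sigma \in S^{\T}.
\en
We write $\E_N$ for the expectation, and $\|h\|^2 = \sum_x h_x^2$ for real
functions $h$ on the lattice.

For the ferromagnetic weights $w_j(s,s') = e^{-\beta (g(s)-g(s'))^2/2}$,
Fr\"ohlich, Simon and Spencer \cite{FSS} discovered the inequality
\be
\E_N \exp\Big\{\sum_x h_x\,\big(g(\sigma_{x+e_j}) - g(\sigma_x)\big)\Big\}
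\leq e^{\|h\|^2/2\beta}.
\en
It is called Gaussian domination. Its second order term is the infrared bound,
by which the Fourier transform of the two-point function is at most $C/|p|^2$,
uniformly in the volume and even at a critical point.

The proof of (1.2) and of its extensions \cite{FILS} rests on reflection
positivity in the planes lying between the sites, which requires the matrices
$w_j$ to be positive semi-definite (see \cite{B} for an exposition, and
\cite{WS} for a recent study of the failure of this property).
Many basic models do not meet this requirement. In the antiferromagnetic Potts
model with $q \geq 3$ states, the matrix $w(s,s') = e^{-\beta 1_{\{s=s'\}}}$ has
$q-1$ negative eigenvalues, and the weight matrix of the hard-core gas has
determinant $-1$. Reflection positivity in the planes through the sites
holds for all measures (1.1) and leads to the chessboard estimates, but it does
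not imply an infrared bound by itself (Section 10). The lace expansion gives
another approach for particular ferromagnets in high dimensions,
cf.\ \cite{Sa}.

One is thus led to ask whether positive definiteness is needed for
Gaussian domination. To our knowledge, this question has been open even for
the two models just mentioned. We show that it is not needed.
Except for the last two sections, one of the following is assumed.

\vskip2mm
(A) \ All entries of the matrices $w_j$ are positive, and $\det w_j \neq 0$.

\vskip1mm
(B) \ $S = \{0,1\}$, $m(s) = \lambda^s$ with $\lambda>0$, and
$w_j(s,s') = 1 - ss'$ (the hard-core gas).

\vskip2mm
\noindent
Condition (A) holds for an open dense set of symmetric pair interactions, which
may be different in different directions. It holds for all Potts models
with a finite non-zero coupling, in any external field.

A real function $F(\sigma)$ is called local of radius $r \geq 1$ if it depends
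only on the spins in $[-r,r]^d$. Its translate centered at $x$ is denoted
by $F_x$. Let $\theta_j$ be the reflection $x_j \mapsto -x_j$, acting on such
functions in the natural way. We say that $F$ is {\it odd} if $\theta_j F = -F$
for some $j$. The letters $C$ and $c$ stand for positive constants depending on
$d$, $m$, $w_1,\dots,w_d$ and $r$ only, and we always assume that $N > 2r+2$.

\vskip5mm
{\bf Theorem 1.1.} {\sl Let $F$ be an odd local function of radius $r$ with
$|F| \leq 1$. Then, for all $h:\T \rightarrow \R$,
\be
\E_N \exp\Big\{\sum_x h_x F_x\Big\} \leq e^{C\|h\|^2}.
\en
}

\vskip2mm
The choice $F = g(\sigma_{e_j}) - g(\sigma_{-e_j})$ gives (1.2) with the
centered difference and another constant. The one-sided difference cannot be
kept, because of antiferromagnetic order. Accordingly, the symbol of the
Laplacian has to be replaced with
$$
\ep(p) = \sin^2 p_1 + \dots + \sin^2 p_d, \quad p \in \frac{2\pi}{N}\,\T.
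$$
Put $\hat h(p) = \sum_x h_x\, e^{i\left<p,x\right>}$. The next statement
requires no symmetry of $F$.

\vskip5mm
{\bf Theorem 1.2.} {\sl Let $F$ be a local function of radius $r$ with
$|F| \leq 1$. If $\hat h$ vanishes on $\{0,\pi\}^d$, then
\be
\E_N \exp\Big\{\sum_x h_x F_x\Big\} \leq
\exp\Big\{\frac{C}{N^d} \sum_{\ep(p) \neq 0} \frac{|\hat h(p)|^2}{\ep(p)}\Big\}.
\en
In particular, for all $p \notin \{0,\pi\}^d$,
\be
\frac{1}{N^d}\ \E_N\,\Big|\sum_x e^{i\left<p,x\right>} F_x\Big|^2 \leq
\frac{C}{\ep(p)}.
\en
}

\vskip2mm
In terms of critical exponents, (1.5) says that $\eta \geq 0$ for every local
observable in all these models.

Bounds on the torus pass to the weak limits of $\P_N$. When several phases
coexist, however, a given Gibbs measure need not be such a limit. This
difficulty is present already for ferromagnets, where Biskup and Chayes
\cite{BC} reach particular states by an approximation argument. Under (A) or (B)
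it disappears. Call a Gibbs measure on $S^{\Z^d}$ periodic if it is invariant
under a subgroup of $\Z^d$ of finite index.

\vskip5mm
{\bf Theorem 1.3.} {\sl Every periodic Gibbs measure $\mu$ is invariant and
reflection positive with respect to all hyperplanes $\{x_j = n\}$, $n \in \Z$.
In particular, it is invariant under $2\Z^d$. Moreover, $(1.3)$ holds with
$\E_\mu$ in place of $\E_N$ for all finitely supported $h$.
}

\vskip5mm
As a consequence, correlations in a periodic pure phase cannot decay slowly.

\vskip5mm
{\bf Corollary 1.4.} {\sl Let $d \geq 3$, and let $\mu$ be a Gibbs measure which
is invariant and ergodic under $2\Z^d$. If $F$ is local of radius $r$ with
$|F| \leq 1$, then
$$
|\cov_\mu(F_x,F_y)| \leq C\,\frac{\log(2+|x-y|)}{1+|x-y|}, \quad x,y \in \Z^d.
$$
For $d \geq 4$ the logarithm may be omitted.
}

\vskip5mm
The proofs use the transfer matrix $T$, which is symmetric but indefinite.
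Under (A) or (B), conjugation by $T$ and by $T^{-1}$ takes local operators to
local operators. Hence all observables located in a slab may be moved to its
middle layer, which gives a representation of correlations in terms of local
operators. Odd observables are represented by antisymmetric operators, and
these change the norm of the identity only in the second order. The argument is
completed by H\"older's inequality for traces, as in \cite{FSS}.
The material is divided as follows.

\vskip3mm
1. Introduction

2. Transfer matrices and locality

3. The hard-core gas

4. Trace representation of correlations

5. Proof of Theorem 1.1

6. Infrared bounds and concentration

7. From the torus to Gibbs measures

8. Covariance representation and decay of correlations

9. Continuous spins

10. Remarks on the hypotheses

\vskip5mm
\section{{\bf Transfer matrices and locality}}

\noindent
The hypotheses do not change when the coordinates are permuted. So we
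work with the first direction and write $\theta = \theta_1$. The torus consists
of $N$ copies of the layer $\LL = (\Z/N\Z)^{d-1}$, which we equip with the
$\ell^\infty$-distance. Denote by $U^{(k)}$ the closed $k$-neighborhood of a set
$U \subset \LL$.

For a configuration $\xi \in S^{\LL}$, put
$$
A(\xi) = \prod_{u \in \LL}
\Big[\,m(\xi_u) \prod_{j=2}^d w_j(\xi_u,\xi_{u+e_j})\Big]^{1/2}.
$$
Let $H$ be the Euclidean space of real functions on the set
$\{\xi: A(\xi)>0\}$. Functions of $\xi$ are identified with multiplication
operators on $H$, and $\|B\|$ is the operator norm. The transfer matrix
$$
T(\xi,\xi') = A(\xi)\, \prod_{u \in \LL} w_1(\xi_u,\xi'_u)\ A(\xi')
$$
is symmetric. Since $N$ is even,
\be
Z = \Tr\,T^N = \Tr\,|T|^N.
\en

The next lemma contains all that we need to know about $T$.

\vskip5mm
{\bf Lemma 2.1.} {\sl The matrix $T$ is invertible. Moreover, there are
algebras $\A(U)$ of operators on $H$, increasing in $U \subset \LL$, with the
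following properties.

\vskip1mm
$a)$ $\A(U)$ contains all functions of $(\xi_u)_{u \in U}$.

$b)$ $\A(U)$ and $\A(V)$ commute whenever ${\rm dist}(U,V) \geq 2$.

$c)$ If $B \in \A(U)$, then $TBT^{-1}$ and $T^{-1}BT$ belong to $\A(U^{(2)})$
and have norms at most $C^{|U|}\,\|B\|$.
}

\vskip5mm
{\bf Proof under (A).} Here $H = \bigotimes_{u \in \LL} \R^S$. Let $\A(U)$
consist of all operators which act as the identity on the factors outside $U$.
Then $a)$ and $b)$ are clear. We have
$$
T = AWA, \quad W = \bigotimes_{u \in \LL} w_1.
$$
Each of the operators $A^{\pm 1}$ and $W^{\pm 1}$ is a product of mutually
commuting invertible factors, attached to single sites or to single edges of
$\LL$. These factors and their inverses have norms at most $C$. When
$B \in \A(U)$ is conjugated by such a product, the factors which do not meet
$U$ commute with $B$ and cancel. At most $C|U|$ factors remain. Thus the norm is
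multiplied by at most $C^{|U|}$, while $U$ is replaced with $U^{(1)}$ in the case
of $A^{\pm 1}$ and is unchanged in the case of $W^{\pm 1}$. Three such
conjugations give $c)$.
\qed

\vskip5mm
\section{{\bf The hard-core gas}}

\noindent
Under (B) the space $H$ is not a tensor product, and another factorization
of $T$ is needed. Identify $\xi$ with the set of occupied sites. Then $H$ has an
orthonormal basis $(v_\xi)$ indexed by the independent subsets of $\LL$, and
$$
T(\xi,\xi') = \lambda^{(|\xi| + |\xi'|)/2}\ 1_{\{\xi \cap \xi' = \emptyset\}}.
$$

{\bf Proof of Lemma 2.1 under (B).} Define the removal operators by
$a_u v_\xi = v_{\xi \setminus \{u\}}$ for $u \in \xi$, and $a_u v_\xi = 0$
otherwise. They commute with each other, $\|a_u\| = 1$, and $a_u^2 = 0$.
The adjoint $a_u^*$ adds a particle at $u$ if this site and its neighbours are
vacant, and gives zero otherwise. Hence $a_u^*$ commutes with $a_{u'}$, unless
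$u$ and $u'$ are equal or adjacent. The operator $n_u = a_u^* a_u$ is the
multiplication by $1_{\{u \in \xi\}}$, and it commutes with $a_{u'}$ and
$a_{u'}^*$ for all $u' \neq u$. Therefore, the unital algebras $\A(U)$ generated
by $a_u$, $a_u^*$ $(u \in U)$ satisfy $a)$ and $b)$.

Put
$$
D = \prod_u \lambda^{n_u/2}, \quad P = \prod_u\, (-1)^{n_u}, \quad
E = \prod_u\, (I + a_u).
$$
Then $Ev_\xi = \sum_{\rho \subset \xi} v_\rho$, and the inclusion-exclusion
formula
$1_{\{\xi \cap \xi' = \emptyset\}} = \sum_{\rho \subset \xi \cap \xi'} (-1)^{|\rho|}$
takes the form
$$
T = D\,E^* P\, E\,D.
$$
This is the classical factorization of Lindstr\"om and Wilf, cf.\ \cite{W}.
Each of the five operators on the right is a product of mutually commuting
factors, which are bounded together with their inverses, since
$(I+a_u)^{-1} = I - a_u$. As before, only the factors with $u \in U$ survive when
$B \in \A(U)$ is conjugated by $D^{\pm 1}$ or $P$, and only those with
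$u \in U^{(1)}$ survive for $E^{\pm 1}$ and $(E^*)^{\pm 1}$. This proves $c)$.
\qed

\vskip5mm
\section{{\bf Trace representation of correlations}}

\noindent
Fix $r \geq 1$. To a function $G(\xi^{-r},\dots,\xi^r)$ of the configurations in
the layers $-r,\dots,r$, we assign the matrices
$$
K_G(\xi^{-r},\xi^r) = \sum_{\xi^{-r+1},\dots,\xi^{r-1}}
G(\xi^{-r},\dots,\xi^r) \prod_{l=-r}^{r-1} T(\xi^l,\xi^{l+1})
$$
and
$$
\Phi(G) = T^{-r} K_G\, T^{-r}.
$$
The map $\Phi$ is linear, and $\Phi(1) = I$. If $G = \prod_l G^l(\xi^l)$ is
a product over the layers, then $K_G = G^{-r}\, T\, G^{-r+1} \cdots T\, G^r$,
that is,
\be
\Phi(G) = \prod_{l=-r}^r \big(T^l G^l\, T^{-l}\big),
\en
where $l$ increases from left to right. We say that $G$ is located at
$u \in \LL$ if in every layer it depends only on the spins in $\{u\}^{(r)}$.
Put $R = 6r+2$.

\vskip5mm
{\bf Lemma 4.1.} {\sl $a)$ If $G$ is located at some point, then
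$\|\Phi(G)\| \leq C\,\max |G|$.

\vskip1mm
$b)$ If $G_1,\dots,G_k$ are located at points with mutual distances at
least $R$, then
$$
\Phi(G_1 \cdots G_k) = \Phi(G_1) \cdots \Phi(G_k).
$$

$c)$ We have $\Phi(\theta G) = \Phi(G)^*$. If $G$ depends only on the layers
$0,\dots,r$, then
$$
\Phi(\theta G \cdot G) = \Phi(G)^*\,\Phi(G).
$$
}

{\bf Proof.} A function located at $u$ is a linear combination of at most $C$
indicators of spin patterns, with coefficients bounded by $\max |G|$. Every
such indicator is a product over the layers. Applying Lemma 2.1 $c)$ at most $r$
times, we see that each factor in (4.1) belongs to $\A(\{u\}^{(3r)})$ and has
norm at most $C$. This gives $a)$.

By linearity, it suffices to check $b)$ and $c)$ for products over the layers.
In $b)$, we have
$$
T^l\, G_1^l \cdots G_k^l\, T^{-l} =
(T^l G_1^l T^{-l}) \cdots (T^l G_k^l T^{-l}).
$$
The operators coming from different functions $G_i$ commute, by Lemma 2.1 $b)$,
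since the corresponding $3r$-neighborhoods are at distance at least 2. So they
may be regrouped. Both assertions in $c)$ follow from (4.1) and
$(T^l G^l T^{-l})^* = T^{-l} G^l T^l$.
\qed

\vskip5mm
Now place functions $G_1,\dots,G_k$ of $2r+1$ layers on the torus, so that their
middle layers follow each other in the cyclic order at distances
$l_1,\dots,l_k > 2r$, where $l_1 + \dots + l_k = N$. Denote the resulting
random variables by $\tilde G_1,\dots,\tilde G_k$.

\vskip5mm
{\bf Proposition 4.2.} {\sl We have
\be
\E_N\, \tilde G_1 \cdots \tilde G_k = \frac{1}{Z}\,
\Tr\big(\Phi(G_1)\,T^{l_1} \cdots \Phi(G_k)\,T^{l_k}\big).
\en
Consequently,
\be
\big|\E_N\, \tilde G_1 \cdots \tilde G_k\big| \leq
\|\Phi(G_1)\| \cdots \|\Phi(G_k)\|.
\en
}

{\bf Proof.} By (1.1), the expectation is equal to
$Z^{-1}\,\Tr\,\prod_i (K_{G_i} T^{l_i - 2r})$. Substituting
$K_{G_i} = T^r\Phi(G_i)\,T^r$ and using the cyclicity of the trace, we get (4.2).
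Next, apply H\"older's inequality for the Schatten norms, with the exponent
$\infty$ for $\Phi(G_i)$ and $N/l_i$ for $T^{l_i}$. By (2.1), the latter norm is
$Z^{l_i/N}$, and the product of these numbers is $Z$.
\qed

\vskip5mm
\section{{\bf Proof of Theorem 1.1}}

\noindent
We prove a somewhat more general statement, whose one-sided form will be used in
Section 7.

\vskip5mm
{\bf Proposition 5.1.} {\sl Let $F$ be local of radius $r$ with $|F| \leq 1$, and
put $B = \Phi(F)$. If the operators $h_x (B + B^*)$ are negative semi-definite
for all $x \in \T$, then $(1.3)$ holds.
}

\vskip5mm
{\bf Proof.} If $t(B+B^*) \leq 0$, then
$$
(I+tB)^*(I+tB) \leq I + t^2 B^*B,
$$
so that $\|I + tB\| \leq 1 + Ct^2$. Also,
$|e^{tF} - 1 - tF| \leq t^2 e^{|t|}$. By Lemma 4.1 $a)$,
\be
\|\Phi(e^{tF})\| \leq 1 + Ct^2 + Ct^2 e^{|t|} \leq e^{C_0 t^2}
\en
with some constant $C_0$ depending on the model and $r$. Translations of $\LL$
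act on $H$ as orthogonal operators commuting with $T$. Hence the same bound
holds for the translates of $F$ along the layer.

The cycle $\Z/N\Z$ can be split into at most $2R$ classes, in each of which the
points are at mutual distances at least $R$ (by a greedy coloring). Taking
products, we split $\T$ into $k \leq (2R)^d$ classes $\Gamma_1,\dots,\Gamma_k$.
Let $\Gamma$ be one of them, and put $X_\Gamma = \sum_{x \in \Gamma} h_x F_x$.

Group the points of $\Gamma$ according to their first coordinate. Then
$e^{kX_\Gamma}$ becomes a product as in Proposition 4.2, with one function
$$
G = \prod_{u:\,(n,u) \in \Gamma} \exp\big\{k\,h_{(n,u)}\, F_{(0,u)}\big\}
$$
for each layer $n$ which meets $\Gamma$. By Lemma 4.1 $b)$, $\Phi(G)$ is the
product of the operators assigned to the single exponentials. Hence, by (4.3)
and (5.1),
$$
\E_N\, e^{kX_\Gamma} \leq \exp\Big\{C_0 k^2 \sum_{x \in \Gamma} h_x^2\Big\}.
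$$
Finally, by the usual H\"older inequality,
$$
\E_N \exp\Big\{\sum_x h_x F_x\Big\} \leq
\prod_{i=1}^k \big(\E_N\, e^{kX_{\Gamma_i}}\big)^{1/k} \leq e^{C_0 k\,\|h\|^2}.
$$
\qed

\vskip2mm
If $\theta F = -F$, then $B^* = -B$ by Lemma 4.1 $c)$. So the hypothesis
of the proposition holds for every $h$, and Theorem 1.1 follows.

\vskip5mm
\section{{\bf Infrared bounds and concentration}}

\noindent
First we remove the symmetry assumption at the cost of one difference.

\vskip5mm
{\bf Lemma 6.1.} {\sl If $F$ is local of radius $r$ with $|F| \leq 1$, then, for
all $h$ and $j$,
\be
\E_N \exp\Big\{\sum_x h_x\,(F_{x+e_j} - F_{x-e_j})\Big\} \leq e^{C\|h\|^2}.
\en
}

{\bf Proof.} Put $F^\pm = \frac{1}{2}\,(F \pm \theta_j F)$ and
$G = F^+_{e_j} - F^+_{-e_j}$. Both $F^-$ and $G$ are odd and have radius at most
$r+1$. The sum in (6.1) is equal to
$$
\sum_x h_x G_x + \sum_x\, (h_{x-e_j} - h_{x+e_j})\,F^-_x.
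$$
It remains to apply Cauchy's inequality and Theorem 1.1.
\qed

\vskip5mm
{\bf Proof of Theorem 1.2.} Define real functions $u^1,\dots,u^d$ on $\T$ by
$$
\hat u^j(p) = \frac{\sin p_j}{2i\,\ep(p)}\ \hat h(p),
$$
with $\hat u^j(p) = 0$ when $\ep(p) = 0$. Comparing the Fourier transforms,
we find that
$$
h_x = \sum_{j=1}^d\, (u^j_{x-e_j} - u^j_{x+e_j}), \qquad
\sum_{j=1}^d \|u^j\|^2 =
\frac{1}{4N^d} \sum_{\ep(p) \neq 0} \frac{|\hat h(p)|^2}{\ep(p)}.
$$
Thus $\sum_x h_x F_x = \sum_j \sum_x u^j_x\,(F_{x+e_j} - F_{x-e_j})$, and (1.4)
follows from (6.1) by H\"older's inequality with $d$ factors.

If $\E\, e^{tX} \leq e^{at^2}$ for all real $t$, then $\E X = 0$ and
$\E X^2 \leq 2a$. Using this in (1.4) with $h_x = t\cos\left<p,x\right>$ and
$h_x = t\sin\left<p,x\right>$ and adding the two bounds, we obtain (1.5).
\qed

\vskip5mm
In dimension at least three, the average of a local function over a block is
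therefore close to its average over the torus, on the scale of the Gaussian
free field.

\vskip5mm
{\bf Corollary 6.2.} {\sl Let $d \geq 3$, and let $Q \subset \T$ be a cube with
$n^d$ sites, where $n$ is even. For $F$ as in Theorem $1.2$ and all $t \geq 0$,
$$
\P_N\Big\{\Big|\frac{1}{n^d}\sum_{x \in Q} F_x -
\frac{1}{N^d}\sum_{x \in \T} F_x\Big| \geq t\,n^{-\frac{d-2}{2}}\Big\}
\leq 2e^{-ct^2}.
$$
}

{\bf Proof.} Let $h = n^{-d}\,1_Q - N^{-d}$. Since $n$ is even, $\hat h$
vanishes on $\{0,\pi\}^d$. We also have $|\hat h| \leq 1$ and
$\|h\|^2 \leq n^{-d}$. The frequencies with $\ep(p) \geq n^{-2}$ contribute at
most $Cn^{2-d}$ to the exponent in (1.4), by Parseval's identity. The same is
true for the remaining ones, since $\ep(p)$ is comparable to the squared
distance from $p$ to $\{0,\pi\}^d$, and
$$
\frac{1}{N^d} \sum_{y \in \Z^d,\ 0<|y| \leq CN/n} \frac{N^2}{|y|^2}
\leq Cn^{2-d}.
$$
Now apply (1.4) to the multiples of $h$, together with Markov's inequality.
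\qed

\vskip5mm
\section{{\bf From the torus to Gibbs measures}}

\noindent
An exponential bound on the torus remains true under any boundary condition, up
to a factor of surface order. A comparison of this kind was used by Biskup and
Koteck\'y \cite{BK} to transfer the consequences of chessboard estimates to
ergodic Gibbs measures.

\vskip5mm
{\bf Lemma 7.1.} {\sl Let $\mu$ be a Gibbs measure on $S^{\Z^d}$, and let $Q$ be
a cube with $n^d$ sites, viewed also as a subset of a torus with $N \geq n+3$.
For every function $G \geq 0$ of the spins in $Q$,
$$
\E_\mu G \leq e^{Cn^{d-1}}\, \E_N G.
$$
}

{\bf Proof.} Let $\nu$ be the measure on $S^Q$ with the free boundary condition.
Under (A), the conditional law of the spins in $Q$ given all other spins has a
density with respect to $\nu$ lying between $e^{-Cn^{d-1}}$ and $e^{Cn^{d-1}}$,
both for $\mu$ and for $\P_N$.

Under (B), every site is vacant with conditional probability at least
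$1/(1+\lambda)$, given all other sites. The conditional law of $\mu$ in $Q$ is
the measure $\nu$ conditioned on the vacancy of certain boundary sites of $Q$.
Hence $\E_\mu G \leq e^{Cn^{d-1}} \E_\nu G$. On the torus, all outer neighbours
of $Q$ are vacant with probability at least $e^{-Cn^{d-1}}$, and then the law in
$Q$ is $\nu$. Hence $\E_\nu G \leq e^{Cn^{d-1}} \E_N G$.
\qed

\vskip5mm
Suppose that $h$ is supported in $Q$, and that $F$ and $h$ satisfy the
hypothesis of Proposition 5.1 on all large tori. Applying the lemma to the
$r$-neighborhood of $Q$, we obtain
\be
\sum_x h_x\, \E_\mu F_x \leq \log \E_\mu \exp\Big\{\sum_x h_x F_x\Big\}
\leq C\|h\|^2 + Cn^{d-1}.
\en
For odd $F$ one may take $h_x = \frac{1}{2C}\,\E_\mu F_x$ on $Q$. This shows that
in any Gibbs measure, periodic or not, the total violation of the reflection
symmetry is at most of surface order.

\vskip5mm
{\bf Corollary 7.2.} {\sl For every Gibbs measure $\mu$, every $F$ as in Theorem
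$1.1$, and every cube $Q$ with $n^d$ sites,
$$
\sum_{x \in Q}\, (\E_\mu F_x)^2 \leq Cn^{d-1}.
$$
}

{\bf Proof of Theorem 1.3.} Let $\mu$ be invariant under a subgroup $\Gamma$ of
finite index. Suppose that $\Phi(F) + \Phi(F)^* \leq 0$ on all large tori, and
apply (7.1) with $h = t\,1_{Q \cap \Gamma}$, $t>0$. Dividing by
$t\,|Q \cap \Gamma|$ and letting first $n \rightarrow \infty$ and then
$t \rightarrow 0$, we get $\E_\mu F \leq 0$.

By Lemma 4.1 $c)$, this applies (after normalization) to
$F = \pm(G - \theta G)$ for any local $G$. It also applies to
$F = -\theta G \cdot G$ for any local $G$ depending on the spins with
$x_1 \geq 0$. So, respectively,
$$
\E_\mu\, \theta G = \E_\mu G \qquad {\rm and} \qquad
\E_\mu\, (\theta G \cdot G) \geq 0.
$$
These are the invariance and the reflection positivity in $\{x_1 = 0\}$.
The other hyperplanes are treated in the same way, since the translates of $\mu$
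are periodic Gibbs measures. The composition of the reflections in two
consecutive hyperplanes is the translation by $2e_j$.

It remains to remove the surface term from (7.1). Let $X = \sum_x h_x F_x$ with
$F$ odd. After a translation, $X$ depends only on the spins in the interior of
a cube $[0,n]^d$. Reflection positivity gives
$\E_\mu e^X \leq (\E_\mu e^{X+X'})^{1/2}$, where $X'$ is the mirror image of
$X$ in $\{x_1 = n\}$. Doubling the box in this way $l$ times in each direction,
we arrive at
$$
\log \E_\mu e^X \leq 2^{-ld}\, \log \E_\mu e^{X^*},
$$
where $X^*$ is the sum of $2^{ld}$ mirror images of $X$ with disjoint supports
in $[0,2^l n]^d$. The reflections $\theta_1,\dots,\theta_d$ commute, so they
produce at most $2^d$ functions from $F$, all of them odd. Group the terms of
$X^*$ accordingly, and apply H\"older's inequality and (7.1). This gives
$$
\log \E_\mu e^{X^*} \leq C\,2^{ld}\,\|h\|^2 + C\,(2^l n)^{d-1}.
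$$
Letting $l \rightarrow \infty$, we conclude that
$\log \E_\mu e^X \leq C\|h\|^2$.
\qed

\vskip5mm
\section{{\bf Covariance representation and decay of correlations}}

\noindent
In infinite volume the infrared bound takes the following form.

\vskip5mm
{\bf Proposition 8.1.} {\sl Let $\mu$ be a periodic Gibbs measure, and let $F$ be
local of radius $r$ with $|F| \leq 1$. Then
\be
\cov_\mu(F_0,F_{2x}) = a + \int_{[-\pi,\pi]^d} e^{i\left<p,x\right>} f(p)\,dp,
\quad x \in \Z^d,
\en
where $a \geq 0$ and $0 \leq f(p) \leq C/|p|^2$. If $\mu$ is ergodic under
$2\Z^d$, then $a = 0$.
}

\vskip5mm
{\bf Proof.} By Theorem 1.3, the random field $(F_{2x} - \E_\mu F)_{x \in \Z^d}$
is stationary. Let $\kappa$ be its spectral measure. The proof of Lemma 6.1
applies to $\mu$, so that, for all finitely supported $h$,
$$
\int |\hat h(p)|^2\,|e^{ip_j} - 1|^2\,d\kappa(p) =
\E_\mu\,\Big|\sum_x h_x\,(F_{2x+2e_j} - F_{2x})\Big|^2 \leq
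C\int |\hat h(p)|^2\,dp.
$$
This extends to complex $h$ by separating the real and imaginary parts.
Trigonometric polynomials are dense among continuous periodic functions, hence
$|e^{ip_j} - 1|^2\,d\kappa \leq C\,dp$. Summing over $j$, we get (8.1) with
$a = \kappa(\{0\})$. In the ergodic case this atom vanishes, by the mean ergodic
theorem.
\qed

\vskip5mm
Thus the spectral measure has no singular continuous part. For $d \geq 5$ the
density $f$ is square integrable, which is the bubble condition.

\vskip5mm
{\bf Proof of Corollary 1.4.} On local functions of the spins with $x_1 \geq 0$,
consider the symmetric non-negative form $[G,G'] = \E_\mu\,(\theta G \cdot G')$.
For such a function $G$ with mean zero, put
$$
b(n) = [G_{2ne_1},G_{2ne_1}], \quad n \geq 0.
$$
By the invariance under $2\Z^d$, the value $[G_{2ke_1},G_{2le_1}]$ depends on
$k+l$ only. Hence $b(n)^2 \leq b(n-1)\,b(n+1)$, by Cauchy's inequality.
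The sequence $b(n)$ is thus convex and bounded, so it is non-increasing.
For $Y = \sum_{k=1}^n G_{4ke_1}$ we get, using Proposition 8.1,
$$
n^2\, b(2n) \leq \sum_{k,l=1}^n b(k+l) = [Y,Y] \leq \E_\mu Y^2 \leq
C \int_{[-\pi,\pi]^d} \Big|\sum_{k=1}^n e^{2ikp_1}\Big|^2\, \frac{dp}{|p|^2},
$$
where $C$ depends also on the radius and the maximum of $|G|$.

The integral of $|p|^{-2}$ over $p_2,\dots,p_d$ is at most
$C\log(2\pi/|p_1|)$ for $d=3$, and it is bounded for $d \geq 4$. Estimating
the sum by $n$ for $|p_1| \leq 1/n$ and using Parseval's identity for the rest,
we obtain
\be
b(n) \leq C\,\frac{\log(2n)}{n}, \quad n \geq 1,
\en
without the logarithm when $d \geq 4$.

Now, we may assume that $|x-y|$ is large and that
$y_1 - x_1 \geq |x-y|/\sqrt d$. After a translation by an element of $2\Z^d$,
we may also assume that $|x_1 + y_1| \leq 2$. Then
$$
F_x - \E_\mu F_x = \theta\,(G'_{u+2ne_1}), \qquad
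F_y - \E_\mu F_y = G_{v+2ne_1},
$$
where $n \geq c\,|x-y|$, the vectors $u,v \in 2\Z^d$ have zero first coordinate,
and $G,G'$ are mean zero functions of radius at most $C$, bounded by 2 and
depending on the spins with $x_1 \geq 0$. The translations by $u$ and $v$
preserve the form $[\cdot,\cdot]$. It remains to apply Cauchy's inequality for
this form, together with (8.2) for $G$ and $G'$.
\qed

\vskip5mm
\section{{\bf Continuous spins}}

\noindent
For observables of a single spin, the finiteness of $S$ is not essential. Let
$(S,m)$ be a probability space, and let $w_j$ be symmetric measurable kernels
bounded away from zero and infinity. Define $\P_N$ as in (1.1), with $m$ as the
reference measure. We use the same letter $w_j$ for the integral operator on
the real space $L^2(m)$.

\vskip5mm
{\bf Proposition 9.1.} {\sl Let $g:S \rightarrow \R$ be bounded. Suppose that
$g\,w_j = w_j M_j$ for some bounded operators $M_j$ on $L^2(m)$,
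$j = 1,\dots,d$. Then $(6.1)$, $(1.4)$ and $(1.5)$ hold for $F = g(\sigma_0)$,
with constants independent of $N$.
}

\vskip5mm
{\bf Proof.} Let $j=1$. The operator $T = AWA$ is symmetric and Hilbert-Schmidt.
Let $M_u$ be the operator $M_1$ acting at the site $u \in \LL$, and put
$B_u = A^{-1} M_u A$. This operator acts on the sites of $\{u\}^{(1)}$, its norm
is bounded independently of $N$, and $g(\xi_u)\,T = TB_u$. Let
$Y = \sum_u t_u\, g(\xi_u)$, where $u$ runs over a set of points at mutual
distances at least 3. Then
$$
e^{-Y}\, T^2\, e^{Y} =
T\, \Big(\prod_u e^{-t_u B_u}\, e^{t_u B_u^*}\Big)\, T.
$$
The left-hand side is $K_G$ for $r=1$ and $G = e^{Y(\xi^1) - Y(\xi^{-1})}$.
So (4.2) and (4.3) hold with the product in the brackets in place of $\Phi(G)$.
Since $B_u^* - B_u$ is antisymmetric, the norm of $e^{-tB_u} e^{tB_u^*}$ is at
most $1 + Ct^2$ for $|t| \leq 1$, and it is at most $e^{C|t|}$ for all $t$.
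This replaces (5.1). The rest of Section 5 gives (6.1), from which (1.4) and
(1.5) were derived.
\qed

\vskip5mm
{\bf Example.} Let $S$ be the circle, $w_j(s,s') = e^{-\beta V(s-s')}$ with
$V$ even, and $g(s) = \cos s$. The hypothesis holds if the Fourier
coefficients $c_n$ of $e^{-\beta V}$ do not vanish and the ratios
$c_n/c_{n \pm 1}$ are bounded. Their signs play no role.

Suppose, for instance, that $V$ is $C^2$-smooth on $[0,2\pi]$ with $V'(0+)>0$,
and that it attains its minimum on the circle at zero only. Then $n^2 c_n$ has a
positive limit for every $\beta>0$. Each $c_n$ is analytic in $\beta$ and is
positive for large $\beta$. Hence the infrared bound holds for all
but countably many $\beta>0$, whatever the shape of $V$ away from zero.

\vskip5mm
\section{{\bf Remarks on the hypotheses}}

\noindent
{\bf Remark 10.1.} The invertibility cannot be dropped from (A). Let $d=3$,
$w_1 \equiv 1$, and let $w_2 = w_3$ be the weight of the Ising model at a low
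temperature. The layers are independent and have long range order. So the sum
of $\sigma_{x+e_1} - \sigma_{x-e_1}$ over a layer has variance of order $N^4$,
whereas (1.3) would give $O(N^2)$. This measure is reflection positive in all
coordinate planes through the sites.

\vskip3mm
{\bf Remark 10.2.} The symmetry of the weights cannot be dropped either.
Let $w$ be the ferromagnetic Potts weight on $S = \Z/3\Z$, and put
$w_1(s,s') = w(s+1,s')$ and $w_j = w$ for $j \geq 2$. If 6 divides $N$, the
spins $\sigma_x - x_1$ form the usual Potts model. At a low temperature, the
left-hand side of (1.5) for $F = 1_{\{\sigma_0 = 0\}}$ is therefore of order
$N^d$ at $p = (2\pi/3,0,\dots,0)$. Similarly, Ising models with couplings of
different signs show that all $2^d$ points of $\{0,\pi\}^d$ have to be excluded
in (1.5).

\vskip3mm
{\bf Remark 10.3.} Our constants depend on the condition numbers of the matrices
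$w_j$ and are much larger than the one in (1.2). The results limit the size of
fluctuations, but we do not derive from them the existence of a phase
transition, as is done in \cite{FSS}. Hard constraints other than (B), such as
proper colorings, are not covered by this argument.

\begin{thebibliography}{9}

\bibitem{B} M. Biskup. Reflection positivity and phase transitions in lattice
spin models. In: Methods of Contemporary Mathematical Statistical Physics,
Lecture Notes in Math. 1970, Springer, 2009, 1--86.

\bibitem{BC} M. Biskup and L. Chayes. Rigorous analysis of discontinuous phase
transitions via mean-field bounds. Comm. Math. Phys. 238 (2003), 53--93.

\bibitem{BK} M. Biskup and R. Koteck\'y. Forbidden gap argument for phase
transitions proved by means of chessboard estimates. Comm. Math. Phys. 264
(2006), 631--656.

\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon. Phase
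transitions and reflection positivity. I. General theory and long range lattice
models. Comm. Math. Phys. 62 (1978), 1--34.

\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer. Infrared bounds, phase
transitions and continuous symmetry breaking. Comm. Math. Phys. 50 (1976),
79--95.

\bibitem{Sa} A. Sakai. Lace expansion for the Ising model. Comm. Math. Phys. 272
(2007), 283--344.

\bibitem{WS} J. Washburn and M. Simons. Link reflection positivity for gradient
Gibbs measures and a sharp discretization threshold for the cosh model.
arXiv:2606.07922 (2026).

\bibitem{W} H. S. Wilf. Hadamard determinants, M\"obius functions, and the
chromatic number of a graph. Bull. Amer. Math. Soc. 74 (1968), 960--964.

\end{thebibliography}

\end{document}
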